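# A LASSO TEST OF THE GLOBAL NULL THAT REACHES THE SPARSE DETECTION BOUNDARY FOR EVERY DESIGN

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The spacing test for least-angle regression gives an exact p-value for the global null under any design. It is unbiased, but it misses sparse signals that other tests detect. The sharp results on sparse detection, on the other hand, require weakly correlated or structured predictors. We show that finite-sample validity and sharp power can be had together, with no condition on the design.

More precisely, we attach an explicit pivot to the lasso at each value of the penalty. Given that the fit is nonzero, this pivot is exactly uniform under the null. The family runs from the spacing test to Pearson's chi-squared test. Combining $O(\log p)$ of these pivots gives a test with no tuning parameter.

Our main theorem concerns its power. Take coefficient magnitudes that the likelihood ratio test can detect in the orthogonal design, and enlarge them by any fixed factor greater than one. Then our test detects them in every design with normalized columns, on every support, for all but a vanishing fraction of the sign patterns. In particular, it reaches the Ingster–Donoho–Jin boundary, with its exact constant, without any incoherence, restricted eigenvalue or sample size assumption.

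## 1. INTRODUCTION

Before selecting variables in a high-dimensional regression, one would like to know whether there is any signal at all. Two theories address this question. Minimax detection theory [Ing97, DJ04, ITV10, ACP11] finds the weakest sparse signals that can be detected when the predictors are close to orthogonal. Post-selection inference [LTTT14, TLT16] builds tests from the lasso path, and obtains exact null distributions however correlated the predictors are.

Much less is known about the power of tests of the second kind. Azaïs, De Castro and Mourareau [ADM18] proved that the spacing test is unbiased. They also observed numerically that it loses to the chi-squared test when several coefficients have comparable sizes. Even in the orthogonal design, its limiting power can stay below one where the Bonferroni test is consistent [TLT16]. One may therefore ask whether the lasso path carries a test that is valid for all designs and also has optimal power. This paper constructs one.

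1.1. **Hypothesis testing using the lasso.** We observe
$$Y=\theta+\xi,\qquad \theta=X\beta^\star,\qquad \xi\sim\mathcal N_n(0,\mathrm{Id}_n),$$
and test $\mathbb H_0:$ "$\theta=0$" against $\mathbb H_1:$ "$\theta\neq0$". Our only assumption on $X\in\mathbb R^{n\times p}$, in force throughout, is the normalization

(H) $$\|X_j\|_2=1\quad\text{for all } j.$$

Any known invertible noise covariance reduces to this case by whitening and rescaling. We write $\varphi$, $\Phi$ and $\bar\Phi=1-\Phi$ for the density, distribution function and tail of a standard normal variable $Z$.

For $\lambda\ge0$, let $\hat\beta_\lambda$ minimize $\frac12\|Y-X\beta\|_2^2+\lambda\|\beta\|_1$. The fit $\hat\theta_\lambda:=X\hat\beta_\lambda$ is unique. It is nonzero exactly when $\lambda$ is below the first knot $\lambda_1:=\|X^\top Y\|_\infty$. In that case, set
$$r:=\|\hat\theta_\lambda\|_2,\qquad b:=\frac{\lambda\|\hat\beta_\lambda\|_1}{r},\qquad d:=\dim\operatorname{span}\{X_j:|X_j^\top(Y-\hat\theta_\lambda)|=\lambda\}.$$

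1.2. **The Path test.** Define

(Pivot) $$S_\lambda:=\frac{\int_r^\infty t^{d-1}\varphi(t+b)\,dt}{\int_0^\infty t^{d-1}\varphi(t+b)\,dt},$$

and put $S_\lambda:=1$ when $\lambda\ge\lambda_1$.

Between the first two knots one has $S_\lambda=\bar\Phi(\lambda_1)/\bar\Phi(\lambda)$, which tends to the spacing statistic as $\lambda\downarrow\lambda_2$. At the other end of the path, $S_0$ is the p-value of the chi-squared test on the range of $X$.

**Theorem 1** (Exact pivots). *Fix $\lambda\ge0$. Under $\mathbb H_0$ and conditionally on $\{\lambda_1>\lambda\}$, the statistic $S_\lambda$ is uniform on $[0,1]$.*

We combine these pivots on the grid
$$\tau_k:=\sqrt{2k},\qquad 0\le k\le k_p:=\lceil2\log p\rceil .$$

---

**Algorithm 1:** Path test

**Data**: An observation $Y$, a design $X$ and a level $\alpha\in(0,1)$.

(1) For $k=0,\dots,k_p$, solve the lasso at $\lambda=\tau_k$ and compute $S_{\tau_k}$;

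(2) Reject $\mathbb H_0$ if $(k+1)(k+2)S_{\tau_k}\le\alpha$ for some $k$.

---

Since $\sum_{k\ge0}\frac1{(k+1)(k+2)}=1$, Theorem 1 shows that the Path test has size at most $\alpha$ for all $n$, $p$ and $X$.

1.3. **Power of the Path test.** In an arbitrary design, large coefficients may cancel and leave $\theta=0$. Any guarantee stated in terms of their magnitudes must therefore exclude some sign patterns. Fix $\eta\in(0,1)$. For $\beta\in\mathbb R^p$, define
$$\mathrm{Bad}(\beta):=2^{-p}\,\#\Big\{\varepsilon\in\{\pm1\}^p:\text{ the Path test has power less than }1-\eta\text{ at }\beta^\star=(\varepsilon_j\beta_j)_j\Big\}.$$
The support and the magnitudes are not averaged over. They may be chosen adversarially, with knowledge of $X$.

Our benchmark is the best test in the orthogonal design. Set $L_a(z):=e^{-a^2/2}\cosh(az)$ and
$$\mathcal H(\beta):=p\;\mathbb E\Big[\Big(\sqrt{\tfrac1p\textstyle\sum_{j}L_{\beta_j}(Z)}-1\Big)^2\Big].$$
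To interpret this quantity, suppose that $X^\top X=\mathrm{Id}_p$ and that the coefficients are drawn independently from the list $\pm\beta_1,\dots,\pm\beta_p$. The Hellinger affinity between the two hypotheses is then $(1-\mathcal H(\beta)/2p)^p$. Hence, as $p\to\infty$, a consistent test exists if and only if $\mathcal H(\beta)\to\infty$, even when the list is known.

**Theorem 2** (Main result). *For all $\alpha,\eta,\kappa\in(0,1)$ there is a constant $C=C(\alpha,\eta,\kappa)$ such that, for all $n$ and $p$, every design satisfying (H), and every $\beta\in\mathbb R^p$,*
$$\mathrm{Bad}\big((1+\kappa)\beta\big)\le C\,\mathcal H(\beta)^{-1/4}.$$

Thus one test, which knows neither the sparsity nor the magnitudes, does in every design what the likelihood ratio test does in the orthogonal one, up to the factor $1+\kappa$.

Theorem 2 rests on an explicit bound. Define
$$\delta_\lambda(a):=\mathbb E(|Z+a|-\lambda)_+^2-\mathbb E(|Z|-\lambda)_+^2,$$
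and
$$y_k:=\sqrt{2\log\frac{4(k+1)(k+2)}{\alpha\eta}},\qquad v_k:=y_k\sqrt{k+1},$$
$$N_k:=\min\{\operatorname{rank}X,\;2pe^{-k}\},\qquad t_k:=400\big(v_k\sqrt{N_k}+v_k^2\big).$$

**Theorem 3** (Finite-sample bound). *For every $\beta\in\mathbb R^p$,*
$$\mathrm{Bad}(\beta)\le\frac9{\sqrt{I(\beta)}},\qquad\text{where}\quad I(\beta):=\max_{0\le k\le k_p}\;\sum_{j=1}^p\min\Big\{1,\frac{\delta_{\tau_k}(\beta_j)}{t_k}\Big\}.$$

The exponent $1/2$ cannot be improved when $\alpha<1-\eta$. Take identical columns and an even number $s$ of equal, very large coefficients. Then $I(\beta)=s$, while $\theta=0$ for a fraction of order $s^{-1/2}$ of the sign patterns.

Recall the Ingster–Donoho–Jin boundary
$$\rho^*(\gamma):=\begin{cases}\gamma-\frac12,&\frac12<\gamma\le\frac34,\\[2pt] (1-\sqrt{1-\gamma})^2,&\frac34<\gamma<1.\end{cases}$$

**Corollary 1.** *Let $\gamma\in(1/2,1)$ and $\rho>\rho^*(\gamma)$. Then $\mathrm{Bad}(\beta)\to0$ as $p\to\infty$, uniformly over $n$, over designs satisfying (H), and over vectors $\beta$ with at least $p^{1-\gamma}$ entries of modulus at least $\sqrt{2\rho\log p}$.*

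The constant is sharp. For $\rho<\rho^*(\gamma)$, with random support and signs, all tests are asymptotically powerless in orthogonal and weakly correlated designs [Ing97, DJ04, ACP11].

*Remark.* Suppose one observes $\mathcal N_p(\mu,\Sigma)$ with $\Sigma$ known and invertible and $\mu$ sparse. After whitening, Corollary 1 applies with $\beta_j=\mu_j\sqrt{(\Sigma^{-1})_{jj}}$. The threshold of innovated higher criticism [HJ10] is therefore reached for every $\Sigma$ and most sign patterns, with no decay condition on the correlations.

1.4. **Comparison with the chi-squared and Bonferroni tests.** The usual sufficient conditions for these two tests carry over to the Path test, with no exceptional signs.

**Theorem 4.** *The Path test has power at least $1-\eta$ in each of the following cases:*

*(i) $\|\theta\|_2^2>t_0$, where $t_0\le C(\alpha,\eta)\sqrt{\operatorname{rank}X}$;*

*(ii) $\|X^\top\theta\|_\infty\ge(1+\kappa)\sqrt{2\log p}$, where $\kappa\in(0,1)$ and $p\ge p_0(\alpha,\eta,\kappa)$.*

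The results have three limits. The noise is Gaussian with known covariance. Each pivot is exact, but their combination is conservative. Finally, optimality refers to the worst case over designs: a particular correlated design may allow still weaker signals to be detected.

1.5. **Previous works.** The spacing test is a case of the Kac–Rice test of [TLT16], and an exact counterpart of the covariance test [LTTT14]. After [ADM18], it was extended to further knots in [AD22] and to random fields in [ADD24].

Theorem 1 uses two known ideas. One is the description of the lasso residual as a projection onto a polyhedron [OPT00, TT12]. The other is conditioning on a direction, which yields the truncated chi tests for groups of variables [LT15, YBJL16]. Here we condition on the direction of the penalized fit, so that no truncation interval has to be computed. The bounds of Section 2.3 involve the Stein statistic whose variance was computed in [BZ21].

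The boundary $\rho^*$ is due to Ingster [Ing97] and Donoho and Jin [DJ04]. General mixtures are treated through the Hellinger distance in [CW14], and thresholded sums of squares were used for testing in [Fan96]. In regression, the boundary was obtained for random designs with independent entries [ITV10] and for weakly correlated designs [ACP11]. Higher criticism can lose its power under strong dependence [HJ08]. Sharp results exist for special structures, such as polynomially decaying correlations [HJ10] and equicorrelation [KG23]. We know of no earlier published test that reaches $\rho^*$ for all designs.

Our proof uses Kleitman's form of the Littlewood–Offord theorem [Kle70]. Its application to sums of symmetric vectors follows Kanter [Kan76].

1.6. **Organization of the paper.** Section 2 proves Theorem 1 and shows that a pivot is small when the lasso fit is correlated with the signal. Section 3 proves Theorems 3 and 4. Its central step is Lemma 5: averaged over its sign, a coefficient raises the expected energy of the fit by at least as much as it would in the orthogonal design. Section 4 derives Corollary 1 and Theorem 2. The classical inequalities we use are stated in the Appendix.

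## 2. DISTRIBUTION OF THE PIVOTS

2.1. **Model and notation.** Let $K_\lambda:=\{z\in\mathbb R^n:\|X^\top z\|_\infty\le\lambda\}$, and let $\Pi_\lambda$ be the Euclidean projection onto $K_\lambda$. The optimality conditions of the lasso give $\hat\theta_\lambda=Y-\Pi_\lambda(Y)$, so that $r=\operatorname{dist}(Y,K_\lambda)$. They also give

(1) $$Q:=\langle Y,\hat\theta_\lambda\rangle=r^2+\lambda\|\hat\beta_\lambda\|_1,$$

and therefore

(2) $$\tfrac12\operatorname{dist}^2(Y,K_\lambda)=\max_\beta\Big\{\langle Y,X\beta\rangle-\tfrac12\|X\beta\|_2^2-\lambda\|\beta\|_1\Big\}.$$

When $r>0$, we have $Q=r(r+b)$. As a function of $Y$, the quantity (2) is even and convex, and its gradient $\hat\theta_\lambda$ is 1-Lipschitz.

2.2. **The conditional law of the norm of the fit.** Let $F$ be the face of $K_\lambda$ whose relative interior contains $\Pi_\lambda(Y)$. When $r>0$, set $w:=\hat\theta_\lambda/r$ and $m:=\langle\theta,w\rangle$.

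**Lemma 1.** *On $\{r>0\}$, the quantities $d$, $b$ and $m$ are functions of $(F,w)$. Given $(F,w)$, the variable $r$ has density proportional to $t^{d-1}\varphi(t+b-m)$ on $(0,\infty)$.*

*Proof.* Fix a nonempty face $f$. The same constraints are active at all points of its relative interior $\operatorname{ri}f$. The corresponding signed columns generate the normal cone $\mathcal C$, and span a subspace $V$. The affine hull of $f$ is $z+V^\perp$ for a unique $z\in V$. Writing $P_V$ for the orthogonal projection onto $V$, we get
$$\{F=f\}=\{Y\in\operatorname{ri}f+\mathcal C\}=\{P_{V^\perp}Y\in\operatorname{ri}f-z\}\cap\{P_VY-z\in\mathcal C\}.$$
On this event $\hat\theta_\lambda=P_VY-z$. If $V=\{0\}$ then $r=0$, so assume $V\ne\{0\}$. Then $d=\dim V$ and, by (1), $b=\langle\Pi_\lambda(Y),w\rangle=\langle z,w\rangle$.

The vector $P_VY-z$ is Gaussian in $V$, with mean $P_V\theta-z$ and identity covariance. It is independent of $P_{V^\perp}Y$. Since $\mathcal C$ is a cone, the event $\{F=f\}$ depends on this vector only through its direction. In polar coordinates, the density of its norm given the direction $w$ is proportional to
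$$t^{d-1}\exp\big(-\tfrac12\|tw+z-P_V\theta\|_2^2\big)\;\propto\;t^{d-1}\varphi(t+b-m).\qquad\square$$

Under $\mathbb H_0$ we have $m=0$. Then $S_\lambda$ is the conditional survival function of $r$, evaluated at $r$. This proves Theorem 1.

2.3. **Distribution under the alternative.** We compare the law of Lemma 1 with Gaussian laws through an elementary fact. Let $g$ and $\tilde g$ be nonnegative functions with positive finite integrals. If $g\ge\tilde g$ to the left of a point and $g\le\tilde g$ to its right, then the proportion of mass to the right is at most as large for $g$ as for $\tilde g$.

**Lemma 2.** *On $\{r>0\}$,*

(3) $$S_\lambda\le\bar\Phi\Big(\frac{Q-d}{\sqrt{Q+r^2}}\Big).$$

*Moreover, for every $\theta$ and every $y\ge0$,*

(4) $$\mathbb P\Big\{r>0,\ \ \langle\xi,\hat\theta_\lambda\rangle<d-1-y\sqrt{r^2+d-1}\Big\}\le\bar\Phi(y).$$

*Proof.* Substitute $t=re^x$ in (Pivot). Then $S_\lambda$ is the proportion of the mass of $e^{\psi}$ that lies on $[0,\infty)$, where $\psi(x)=d\cdot x-\frac12(re^x+b)^2$. We have $\psi'(0)=d-Q$. Since $b\ge0$, the function $-\psi''(x)=2r^2e^{2x}+rbe^x$ is increasing, and it equals $Q+r^2$ at $0$. So $\psi$ lies above its second-order Taylor polynomial at $0$ on the left, and below it on the right. The comparison gives (3).

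For (4), let $\chi(t)=(d-1)\log t-\frac12(t+b-m)^2$ for $t>0$, and $\chi(t)=-\infty$ otherwise. The function $-\chi''(t)=1+(d-1)/t^2$ is non-increasing. So $\chi$ lies below its second-order Taylor polynomial at $r$ on the left, and above it on the right. Since $r(r+b-m)=\langle\xi,\hat\theta_\lambda\rangle$, the conditional distribution function of $r$, evaluated at $r$, is at most
$$\Phi\Big(\frac{-\chi'(r)}{\sqrt{-\chi''(r)}}\Big)=\Phi\Big(\frac{\langle\xi,\hat\theta_\lambda\rangle-d+1}{\sqrt{r^2+d-1}}\Big).$$
By Lemma 1, that value of the distribution function is conditionally uniform. This gives (4). □

**Proposition 5.** *Let $\lambda\ge0$ and $y\ge2$. Outside an event of probability at most $\bar\Phi(y)$,*
$$\langle\theta,\hat\theta_\lambda\rangle>3y\sqrt Q+\tfrac12y^2\quad\Longrightarrow\quad S_\lambda\le\bar\Phi(y).$$

*Proof.* Discard the event in (4). We may assume $r>0$, since otherwise the premise fails. As $r^2\le Q$,
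$$\langle\theta,\hat\theta_\lambda\rangle=Q-\langle\xi,\hat\theta_\lambda\rangle\le Q-d+1+y\sqrt{Q+d}.$$
Suppose that $S_\lambda>\bar\Phi(y)$. If $d\le Q$, then (3) gives $Q-d\le y\sqrt{2Q}$, and the right side is at most $2y\sqrt{2Q}+1$. If $d>Q$, the right side is at most
$$1+y\sqrt{2Q}+y\sqrt{d-Q}-(d-Q)\le1+y\sqrt{2Q}+\tfrac14y^2 .$$
Both bounds are at most $3y\sqrt Q+y^2/2$. □

## 3. POWER OF THE PATH TEST

3.1. **The energy of the fit.** For $\theta\in\mathbb R^n$, define
$$G_k(\theta):=\mathbb E\operatorname{dist}^2(\theta+\xi,K_{\tau_k}),\qquad D_k(\theta):=G_k(\theta)-G_k(0).$$

**Lemma 3.** *One has $G_k(0)\le N_k$. The function $D_k$ is even, convex and nonnegative, and $\sqrt{D_k}$ is 1-Lipschitz.*

*Proof.* Since $K_{\tau_k}\supset K_0=\ker X^\top$, we have $G_k(0)\le\operatorname{rank}X\le p$. This settles $k=0$. For $k\ge1$, put $x=2\bar\Phi(\tau_k)$, so that $x\le e^{-k}/\sqrt\pi<1/4$. Lemma 9 gives
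$$G_k(0)\le-2p\log(1-x)\le\frac{2px}{1-x}\le2pe^{-k}.$$

The function $D_k$ is even and convex and vanishes at $0$, so it is nonnegative. Its gradient is 2-Lipschitz, hence
$$0\le D_k(\theta+h)\le D_k(\theta)+\langle\nabla D_k(\theta),h\rangle+\|h\|_2^2 .$$
The choice $h=-\nabla D_k(\theta)/2$ shows that $\|\nabla D_k\|_2^2\le4D_k$. The same display then gives $D_k(\theta+h)\le(\sqrt{D_k(\theta)}+\|h\|_2)^2$ for all $h$. □

In the rest of this section, $r_k$ and $Q_k$ denote $r$ and $Q$ at $\lambda=\tau_k$. We also set $k':=\max\{k-1,0\}$.

**Lemma 4.** *For all $k\ge0$, one has $Q_k\le(k+1)\,r_{k'}^2$.*

*Proof.* We have $Q_0=r_0^2$. For $k\ge1$, evaluate the objective in (2), with $\lambda=\tau_{k-1}$, at $\hat\beta_{\tau_k}$. This gives
$$r_{k-1}^2\ge r_k^2+2(\tau_k-\tau_{k-1})\|\hat\beta_{\tau_k}\|_1 .$$
Since $\tau_k/(\tau_k-\tau_{k-1})\le2k$, identity (1) yields $Q_k\le r_k^2+k(r_{k-1}^2-r_k^2)\le kr_{k-1}^2$. □

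**Proposition 6.** *If $D_k(\theta)>t_k$ for some $k\le k_p$, then the Path test has power at least $1-\eta$ at $\theta$.*

*Proof.* **Step 1:** Take the smallest such $k$, and write $D,N,y,v$ for $D_k(\theta),N_k,y_k,v_k$. Note that $2\le y\le v$ and

(5) $$\bar\Phi(y)\le e^{-y^2/2}\le\min\Big\{\frac\eta8,\ \frac{\alpha}{(k+1)(k+2)}\Big\}.$$

If $k\ge1$, then $N_{k-1}\le eN$, and minimality of $k$ gives $D_{k-1}(\theta)\le t_{k-1}\le\sqrt e\,t_k<2D$. So in all cases
$$G_{k'}(\theta)\le4(N+D)\qquad\text{and}\qquad G_k(\theta)\le N+D.$$

**Step 2:** The distance to a set is 1-Lipschitz. By Lemma 8 and (5), each of the following bounds fails with probability at most $\eta/8$:
$$r_{k'}\le2\sqrt N+2\sqrt D+y,\qquad r_k\ge\sqrt{G_k(\theta)}-\tfrac32y,\qquad \operatorname{dist}(\xi,K_{\tau_k})\le\sqrt{G_k(0)}+y.$$
Assume that all three hold. The first bound and Lemma 4 give
$$6y\sqrt{Q_k}+y^2\le12v(\sqrt N+\sqrt D)+7v^2 .$$
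The second gives $r_k^2\ge G_k(\theta)-3y\sqrt{G_k(\theta)}$. By convexity of (2) and the third bound,
$$2\langle\theta,\hat\theta_{\tau_k}\rangle\ge r_k^2-\operatorname{dist}^2(\xi,K_{\tau_k})\ge D-5v(\sqrt N+\sqrt D)-v^2 .$$

**Step 3:** The premise of Proposition 5 therefore holds if $D>17v(\sqrt N+\sqrt D)+8v^2$. Since $17v\sqrt D\le(D+289v^2)/2$, it is enough that $D>34v\sqrt N+305v^2$, and this follows from $D>t_k$. By Proposition 5 and (5), the test rejects with probability at least $1-\eta/2$. □

3.2. **Proof of Theorem 4.** Since $\theta$ lies in the range of $X$, we have $D_0(\theta)=\|\theta\|_2^2$. So (i) follows from Proposition 6.

For (ii), put $u=\sqrt{2\log p}$ and $k=\lceil(1+\kappa/3)^2\log p\rceil\le k_p$. For large $p$,
$$(1+\kappa/3)u\le\tau_k\le(1+\kappa/2)u .$$
With probability at least $1-2p\bar\Phi(u)-\bar\Phi(\kappa u/4)$, which tends to one, we have $\|X^\top\xi\|_\infty\le u$ and $\lambda_1\ge(1+3\kappa/4)u$. Assumption (H) gives $\|\hat\beta_{\tau_k}\|_1\ge r_k\ge\lambda_1-\tau_k$. On that event, (1) thus yields $Q_k\ge\kappa u^2/4$ and
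$$\langle\theta,\hat\theta_{\tau_k}\rangle\ge Q_k-u\|\hat\beta_{\tau_k}\|_1\ge\Big(1-\frac u{\tau_k}\Big)Q_k\ge\frac\kappa4\,Q_k .$$
Since $y_k^2=O(\log\log p)$, the premise of Proposition 5 holds with $y=y_k$ once $p$ is large. We conclude by (5). □

3.3. **Convexity along each predictor.** The next lemma is the reason why no condition on the design is needed. However many other predictors are active, the correlation of the residual with $X_j$ stays in $[-\lambda,\lambda]$. This limits how much of a signal along $X_j$ can be left out of the fit.

**Lemma 5.** *For all $\theta\in\mathbb R^n$, all $a\in\mathbb R$ and all $j,k$,*
$$\frac{D_k(\theta+aX_j)+D_k(\theta-aX_j)}2\ \ge\ D_k(\theta)+\delta_{\tau_k}(a).$$

*Proof.* Put $\lambda=\tau_k$. Write $\xi=ZX_j+\xi'$, with $\xi'$ orthogonal to $X_j$ and independent of $Z$. Condition on $\xi'$, and define
$$Y_x:=\theta+\xi'+xX_j,\qquad g(x):=\tfrac12\big[\operatorname{dist}^2(Y_x,K_\lambda)+\operatorname{dist}^2(Y_{-x},K_\lambda)\big].$$
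Differentiating and using the definition of $K_\lambda$,
$$g'(x)=2x-\langle X_j,\Pi_\lambda(Y_x)\rangle+\langle X_j,\Pi_\lambda(Y_{-x})\rangle\ge2(x-\lambda).$$
Also $g'(x)\ge0$ for $x\ge0$, because $g$ is even and convex. Hence $g(x)-(|x|-\lambda)_+^2$ is a non-decreasing function of $|x|$.

The variable $|Z+a|$ is stochastically larger than $|Z|$; this is Anderson's inequality [And55] in dimension one. It follows that
$$\mathbb E[g(Z+a)-g(Z)\mid\xi']\ge\delta_\lambda(a).$$
By symmetry of $Z$, the expectation of the left side is $\frac12[G_k(\theta+aX_j)+G_k(\theta-aX_j)]-G_k(\theta)$. □

3.4. **Proof of Theorem 3.** Let $k$ attain the maximum in $I:=I(\beta)$. Write $D=D_k$, $t=t_k$ and $\delta_j=\delta_{\tau_k}(\beta_j)$. By Lemma 3, the set $A:=\{D\le t\}$ is closed, convex and symmetric, and is a neighbourhood of the origin.

Let $\varepsilon$ be uniform on $\{\pm1\}^p$. For a set of indices $B$, put $W_B:=\sum_{j\in B}\varepsilon_j\beta_jX_j$, and let $W$ be the sum over all indices. By Proposition 6, it suffices to prove that
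$$\mathbb P\{W\in A\}\le9/\sqrt I .$$
Call $B$ *escaping* if $\mathbb P\{W_B\notin A\}\ge1/4$.

**Step 1:** If $\delta_j>t$, then Lemma 5 at $\theta=0$ gives $D(\pm\beta_jX_j)>t$. So $\{j\}$ is escaping.

**Step 2:** Let $B$ consist of indices with $\delta_j\le t$, and suppose that $\sum_{j\in B}\delta_j\ge18t$. We claim that $B$ is escaping.

Label the elements of $B$ as $1,\dots,\ell$, and let $W_0=0,W_1,\dots,W_\ell$ be the partial sums. Let $T$ be the first $i$ with $W_i\notin A$, and put $T=\ell$ if there is none. Lemma 7 gives $|\beta_j|\le\tau_k+\sqrt t\le2\sqrt t$ on $B$. Since $W_{T-1}\in A$ and $\sqrt D$ is 1-Lipschitz, we get $D(W_T)\le9t$.

By Lemma 5, $D(W_i)-\sum_{j\le i}\delta_j$ is a submartingale. Optional stopping gives
$$9t\ge\mathbb E\,D(W_T)\ge\mathbb E\sum_{j\le T}\delta_j\ge18t\;\mathbb P\{W_i\in A\text{ for all }i\}.$$
So $W_T\notin A$ with probability at least $1/2$. In that case, by convexity, at least one of the two points $W_T\pm(W_\ell-W_T)$ lies outside $A$. Given the signs up to time $T$, these two points have the same law. This proves the claim.

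**Step 3:** Group the indices with $\delta_j\le t$ greedily into blocks with total $\sum\delta_j$ between $18t$ and $19t$. The remaining indices have total less than $18t$. Together with the singletons of Step 1, this gives $M$ disjoint escaping sets, where $M+1\ge I/19$.

Let $M'$ be the number of these sets for which $W_B\notin A$. Then $M'$ is stochastically larger than a binomial variable with parameters $(M,1/4)$, and so $\mathbb E(M'+1)^{-1}\le4/(M+1)$.

Multiply each of the $M$ sums $W_B$ by a new independent uniform sign. This does not change the law of $W$. Condition on everything except the new signs of the $M'$ sums lying outside $A$, and apply Lemma 10. By Jensen's inequality,
$$\mathbb P\{W\in A\}\le\mathbb E(M'+1)^{-1/2}\le\frac2{\sqrt{M+1}}\le\frac{2\sqrt{19}}{\sqrt I}\le\frac9{\sqrt I}.\qquad\square$$

## 4. THE DETECTION BOUNDARY

In this section, $C$ denotes constants that depend only on $\alpha,\eta,\kappa$ and may change from line to line. The definition of $t_k$ gives

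(6) $$t_k\le C(k+1)^2\big(1+\sqrt{pe^{-k}}\big).$$

4.1. **Proof of Corollary 1.** Since $\rho^*(\gamma)<1$, we may decrease $\rho$ and assume $\rho<1$. Put $q=\min\{4\rho,1\}$ and $k=\lfloor q\log p\rfloor$. By Lemma 7, each of the $p^{1-\gamma}$ large entries satisfies $\delta_{\tau_k}(\beta_j)\ge p^{-(\sqrt q-\sqrt\rho)^2-o(1)}$. By (6), $t_k\le p^{(1-q)/2+o(1)}$. Hence $I(\beta)\ge p^{c-o(1)}$ uniformly, where
$$c=1-\gamma-(\sqrt q-\sqrt\rho)^2-\tfrac12(1-q).$$

If $\rho\le1/4$, then $c=\rho-(\gamma-\frac12)$. This is positive because $\rho^*(\gamma)\ge\gamma-\frac12$ for all $\gamma$.

If $\rho>1/4$, then $c=1-\gamma-(1-\sqrt\rho)^2$. For $\gamma>3/4$, this is positive by the definition of $\rho^*$. For $\gamma\le3/4$, it is positive because $(1-\sqrt\rho)^2<1/4$.

Theorem 3 concludes the proof. □

4.2. **A bound on the Hellinger distance.** Put $u:=\sqrt{2\log p}$. In this subsection, norms of functions are taken under the standard Gaussian measure. For $a\ge0$, define
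$$\omega(a):=\inf\big\{p^{-1/2}\|f\|_2+\|g\|_1\ :\ f+g=L_a-1\big\}.$$

**Lemma 6.** *Let $\Omega:=\sum_j\omega(|\beta_j|)$. Then $\mathcal H(\beta)\le4\Omega^2+2\Omega$. Moreover,*
$$\omega(a)\le\min\big\{2,\ p^{-1/2}a^2e^{a^2/2}\big\}\ \text{ for all }a\ge0,\qquad \omega(a)\le3e^{-(u-a)^2/2}\ \text{ for }u/2\le a\le u.$$

*Proof.* If $x=x_1+x_2\ge-1$, then
$$(\sqrt{1+x}-1)^2\le\min\{x^2,|x|\}\le4x_1^2+2|x_2|.$$
Given decompositions $L_{\beta_j}-1=f_j+g_j$, apply this with $x_1=\frac1p\sum f_j$ and $x_2=\frac1p\sum g_j$. The triangle inequality gives the first claim.

The choice $f=0$ gives $\omega(a)\le2$. The choice $g=0$ gives the second term in the minimum, since
$$\|L_a-1\|_2^2=\cosh(a^2)-1\le a^4e^{a^2}.$$

For the last bound, take $g=L_a\mathbb 1_{\{|z|>u\}}$ and $f=L_a\mathbb 1_{\{|z|\le u\}}-1$. Then $\|g\|_1=\mathbb P\{|Z+a|>u\}\le e^{-(u-a)^2/2}$. Next, $\cosh^2x\le\cosh2x$ gives
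$$\|L_a\mathbb 1_{\{|z|\le u\}}\|_2^2\le e^{a^2}\bar\Phi(2a-u)\le e^{a^2-(2a-u)^2/2}=p\,e^{-(u-a)^2}.$$
Finally, $p^{-1/2}=e^{-u^2/4}\le e^{-(u-a)^2/2}$. □

4.3. **Proof of Theorem 2.** Since $\mathcal H(\beta)\le2p$ and $\mathrm{Bad}\le1$, we may assume that $\mathcal H(\beta)\ge1$ and that $p$ exceeds any given constant. Put
$$a_j=|\beta_j|,\qquad \nu=\kappa/4,\qquad I=I((1+\kappa)\beta),\qquad M=\#\{j:a_j>(1-\nu)u\}.$$
We first show that

(7) $$\Omega\le CI+2M.$$

**Step 1:** The $M$ largest entries contribute at most $2M$ to $\Omega$. For the entries with $a_j<1$, use the term $k=0$ in $I$ and the identity $\delta_0(a)=a^2$. This gives $\sum_{a_j<1}a_j^2\le t_0I\le CI\sqrt p$. By Lemma 6, these entries contribute at most $CI$.

**Step 2:** For an integer $i\ge1$, let
$$J_i=\{j:\ i\le a_j<i+1,\ \ a_j\le(1-\nu)u\},$$
and suppose that $J_i$ is nonempty. Put
$$\lambda=\min\{2i,u\},\qquad \tilde a=(1+\nu)i,\qquad k=\lfloor\lambda^2/2\rfloor\le k_p .$$
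Since $i\le(1-\nu)u$, we have $0\le\lambda-\tilde a\le i$. For $j\in J_i$, Lemma 7 gives
$$\delta_{\tau_k}\big((1+\kappa)a_j\big)\ge\bar\Phi(\lambda-\tilde a+1)\ge\varphi(\lambda-\tilde a+2)\ge e^{-Ci}\,e^{-(\lambda-\tilde a)^2/2}.$$
As $pe^{-\lambda^2/2}\ge1$ and $k\le2i^2$, inequality (6) gives $t_k\le e^{Ci}\sqrt p\,e^{-\lambda^2/4}$. By the definition of $I$,

(8) $$\#J_i\le I\,e^{Ci}\sqrt p\,\exp\Big(-\frac{\lambda^2}4+\frac{(\lambda-\tilde a)^2}2\Big).$$

**Step 3:** For $j\in J_i$,

(9) $$\omega(a_j)\le e^{Ci}\,p^{-1/2}\exp\Big(\frac{\lambda^2}4-\frac{(\lambda-i)^2}2\Big).$$

Indeed, if $2i\le u$, the right side equals $e^{Ci}p^{-1/2}e^{i^2/2}$, and the first bound on $\omega$ in Lemma 6 applies. If $2i>u$, it equals $e^{Ci}e^{-(u-i)^2/2}$. The second bound then applies, because $(u-a_j)^2\ge(u-i)^2-2i$.

Now $\lambda-i=(\lambda-\tilde a)+\nu i$ is a sum of nonnegative terms. So $(\lambda-i)^2\ge(\lambda-\tilde a)^2+\nu^2i^2$. Multiplying (8) by (9) gives
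$$\sum_{j\in J_i}\omega(a_j)\le I\exp\big(Ci-\nu^2i^2/2\big).$$
This is summable over $i$, which proves (7).

**Step 4:** Theorem 3 gives $\mathrm{Bad}((1+\kappa)\beta)\le9I^{-1/2}$.

Next, $(1+\kappa)(1-\nu)\ge1+\kappa/2$. So for each of the $M$ largest entries, the vector $(1+\kappa)\beta_jX_j$ lies outside $K_{(1+\kappa/2)u}$. By Lemma 10, the signal $\theta$ lies in this set for at most a fraction $(M+1)^{-1/2}$ of the sign patterns. Theorem 4(ii), with $\kappa/2$ in place of $\kappa$, covers all the other patterns. Hence $\mathrm{Bad}((1+\kappa)\beta)\le(M+1)^{-1/2}$.

Together with (7), these two bounds give $\mathrm{Bad}((1+\kappa)\beta)\le C\,\Omega^{-1/2}$. Finally, Lemma 6 and $\mathcal H(\beta)\ge1$ imply $\Omega\ge\sqrt{\mathcal H(\beta)}/4$. □

## APPENDIX

**Lemma 7.** *The function $\delta_\lambda(a)$ is nonnegative, even in $a$, non-decreasing in $|a|$ and non-increasing in $\lambda$. It satisfies $\delta_0(a)=a^2$ and $\delta_\lambda(a)\ge(|a|-\lambda)_+^2$. For $a\ge1$, it also satisfies $\delta_\lambda(a)\ge\bar\Phi(\lambda-a+1)$.*

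*Proof.* The function is even and vanishes at $0$, and its second derivative is $2\,\mathbb P\{|Z+a|>\lambda\}$. So for $a\ge0$,
$$\delta_\lambda(a)=2\int_0^a(a-x)\,\mathbb P\{|Z+x|>\lambda\}\,dx .$$
This gives the monotonicity properties and the value of $\delta_0$. The probability in the integral is at least $1/2$ for $x\ge\lambda$, and at least $\bar\Phi(\lambda-a+1)$ for $x\ge a-1$. The two lower bounds follow. □

**Lemma 8** (Gaussian concentration, see [BLM13]). *If $f:\mathbb R^n\to[0,\infty)$ is 1-Lipschitz, then $\operatorname{Var}f(\xi)\le1$, and each tail of $f(\xi)-\mathbb Ef(\xi)$ beyond $y\ge0$ has probability at most $e^{-y^2/2}$. In particular, with $G=\mathbb Ef(\xi)^2$, each of the events $\{f(\xi)>\sqrt G+y\}$ and $\{f(\xi)<\sqrt G-1-y\}$ has probability at most $e^{-y^2/2}$.*

**Lemma 9** (Šidák [Šid67], Talagrand [Tal96]). *Under (H), for $\lambda>0$,*
$$\mathbb P\{\xi\in K_\lambda\}\ge(1-2\bar\Phi(\lambda))^p\qquad\text{and}\qquad\mathbb E\operatorname{dist}^2(\xi,K_\lambda)\le-2\log\mathbb P\{\xi\in K_\lambda\}.$$

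The second bound is Talagrand's transportation inequality $W_2^2\le2\,\mathrm{KL}$, applied to the Gaussian measure conditioned on $K_\lambda$. Related bounds on expected squared distances to intersections of convex sets appear in [COM26].

**Lemma 10** (Kleitman [Kle70]; see [Bol86, §4]). *Let $A\subset\mathbb R^n$ be a closed, convex, symmetric neighbourhood of the origin, and let $x_1,\dots,x_m\notin A$. For independent uniform signs $\varepsilon_i$ and every $z\in\mathbb R^n$,*
$$\mathbb P\Big\{z+\sum_{i=1}^m\varepsilon_ix_i\in A\Big\}\le2^{-m}\binom m{\lfloor m/2\rfloor}\le\frac1{\sqrt{m+1}}.$$

This is the Littlewood–Offord theorem in normed spaces, applied to the gauge of $A$ after taking the quotient by its kernel.
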